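\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\def\E{\mathbb{E}}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\N{\mathbb{N}}
\def\X{\mathrm{X}}
\newcommand{\Elog}{\E^{\log}}
\newcommand{\ud}{\,\mathrm{d}}

\begin{document}

\title[Limits and exact models for multidimensional patterns]{Limits and exact models for the multidimensional Szemer\'edi theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11B30; Secondary 37A44, 05D10}
\keywords{Szemer\'edi's theorem, correspondence principle, limit objects, uniformity norms}

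\begin{abstract}
The least density of $k$-term progressions in a subset of $\Z_p$ of given density is known to converge as $p\to\infty$. The proofs of this fact, and the known formulas for the limit, use Fourier analysis of order $k-2$. We obtain convergence and an exact model in every dimension, without any inverse theorem. For each finite $P\subset\Z^d$, the least density of homothetic copies of $P$ in a subset of $[N]^d$ of given density converges as $N\to\infty$. Moreover, if copies with ratio $t$ are given weight $1/t$, then the limits of pattern densities of finite sets are precisely the multiple ergodic averages of measure-preserving $\Z^d$-systems. It follows that the optimal constant in the Furstenberg--Katznelson theorem is attained by a system and equals the limit of the finite logarithmic constants. The same results hold for all homogeneous polynomial patterns.
\end{abstract}

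\maketitle

\section{Introduction}

\noindent In its counting form, Szemer\'edi's theorem says that a set of density $\alpha$ contains a proportion of all $k$-term progressions that is bounded below in terms of $\alpha$ and $k$. Let $m_k(\alpha,\Z_p)$ be the least such proportion for subsets of the cyclic group of prime order $p$. Green asked whether there is an asymptotically optimal constant in this statement. The answer is due to Croot \cite{Croot} for $k=3$ and to Candela and Sisask \cite{CS} in general.

\begin{theorem}[Croot; Candela--Sisask]\label{thm:croot}
For all $k\geq 3$ and $\alpha\in[0,1]$, the quantity $m_k(\alpha,\Z_p)$ has a limit as $p\to\infty$.
\end{theorem}

\noindent Sisask \cite{Sisask} wrote the limit for $k=3$ as an infimum over functions on the circle. Candela and Szegedy \cite{CSz} did the same for $k=4$ with a filtered two-dimensional torus. In \cite[\S7]{CSz} they contrast such \emph{models}, which approximate the densities of a sequence of sets, with \emph{limit objects}, which reproduce the limiting densities exactly.

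All of these proofs describe the structured part of a set explicitly and then rebuild it on another group. For the multidimensional Szemer\'edi theorem of Furstenberg and Katznelson \cite{FK}, that method would require an inverse theorem for directional uniformity norms, of which only special cases are in the literature (see \cite{Leng,Frames}). The purpose of this paper is to prove convergence, and to construct exact limit objects, by a method that needs no structure theory. We work in boxes, and we allow polynomial patterns of the following kind.

\begin{defn}[Patterns]
Fix positive integers $d,a_1,\dots,a_d$, and put $a=a_1+\dots+a_d$. For $t\in\N$ and $v\in\Z^d$ let
\[
t\star v=(t^{a_1}v_1,\dots,t^{a_d}v_d),\qquad\text{and let}\qquad B_N=\prod_{j=1}^d\{0,1,\dots,N^{a_j}-1\}.
\]
A \emph{pattern} is a finite set $P\subset\Z^d$ with at least two elements. Its \emph{copies} are the sets $x+t\star P$ with $x\in\Z^d$ and $t\in\N$.
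\end{defn}

\noindent If all $a_j$ equal $1$, these are the homothetic copies of $P$. Other exponents give, for instance, progressions with square difference and the corners $(x,y),(x+t,y),(x,y+t^2)$. Every one-parameter configuration in the theorem of Bergelson and Leibman \cite{BL} is a linear image of such a homogeneous one.

We write $\E$ for the average over a finite set, and $\Elog_{t\leq N}$ for the average over $[N]=\{1,\dots,N\}$ with weights proportional to $1/t$.

\begin{defn}[$P$-averages over a box]
For $A\subset B_N$ let
\[
I_{A,P}(t)=N^{-a}\,\big|\{x\in\Z^d: x+t\star P\subset A\}\big|,
\]
which vanishes for $t\geq N$. We define
\[
S_P(A:B_N)=\E_{t\leq N}\,I_{A,P}(t),\qquad S^{\log}_P(A:B_N)=\Elog_{t\leq N}\,I_{A,P}(t).
\]
Their minima over the sets with $|A|\geq\alpha N^a$ are denoted by $m_P(\alpha,B_N)$ and $m_P^{\log}(\alpha,B_N)$.
\end{defn}

\noindent Our first result answers the analogue of Green's question for boxes of every dimension.

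\begin{theorem}\label{thm:conv}
For every pattern $P$ and every $\alpha\in[0,1]$, the sequence $m_P(\alpha,B_N)$ converges as $N\to\infty$. For every $r$, so does the minimum of $\sum_{i=1}^r S_P(A_i:B_N)$ over all colourings $B_N=A_1\sqcup\dots\sqcup A_r$.
\end{theorem}

\noindent The limit objects in our second result are measure-preserving systems.

\begin{defn}[$P$-average over a system]
A \emph{system} $\X=(X,\mu,T,A)$ is a probability space with a measure-preserving $\Z^d$-action $T$ and a measurable set $A$. Its \emph{correlation sequence} for $P$, and its \emph{$P$-average}, are
\[
I_{\X,P}(t)=\mu\Big(\bigcap_{v\in P}T^{-t\star v}A\Big),\qquad S_P(\X)=\lim_{M\to\infty}\E_{t\leq M}\,I_{\X,P}(t).
\]
The limit exists by a theorem of Walsh \cite{Walsh}. We put $c_P(\alpha)=\inf\{S_P(\X):\mu(A)\geq\alpha\}$.
\end{defn}

\noindent Thus $c_P(\alpha)$ is the optimal constant in the multiple recurrence theorem for $P$. The usual Furstenberg correspondence retains only the copies of $P$ with bounded $t$. These carry a vanishing share of the finite count, so the resulting system need not have the right $P$-averages. We show that a different system does.

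\begin{theorem}[A lossless correspondence principle]\label{thm:main}\hfill
\begin{enumerate}
\item Let $A_n\subset B_{N_n}$ with $N_n\to\infty$. Then there is a system $\X$ such that, along a subsequence,
\[
|A_n|/N_n^a\to\mu(A)\qquad\text{and}\qquad S_P^{\log}(A_n:B_{N_n})\to S_P(\X)\quad\text{for every pattern }P.
\]
\item For every system $\X$ there are sets $A_N\subset B_N$ such that these limits hold as $N\to\infty$ through all positive integers.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
For every pattern $P$ and every $\alpha\in[0,1]$, the infimum defining $c_P(\alpha)$ is attained, and
\begin{equation}\label{eq:main}
\lim_{N\to\infty}m_P^{\log}(\alpha,B_N)\;=\;\lim_{N\to\infty}\;\inf_{\X:\,\mu(A)\geq\alpha}\Elog_{t\leq N}\,I_{\X,P}(t)\;=\;c_P(\alpha).
\end{equation}
\end{corollary}

\noindent Lower bounds in multiple recurrence that are uniform over all systems go back to \cite{BHMP}. The second equality in \eqref{eq:main} gives such a bound with the sharp constant, even though the averages themselves have no uniform rate of convergence. Attainment does not follow from weak compactness alone, because $S_P(\X)$ is not weakly continuous in $\mu$.

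\begin{example}
Let $d=2$, $a_1=a_2=1$ and $P=\{0,1\}^2$. By Theorem \ref{thm:conv}, the least number of monochromatic axis-parallel squares in an $r$-colouring of $[N]^2$ is $(\gamma_r+o(1))N^3$ for some constant $\gamma_r$. By Corollary \ref{cor:main}, the least logarithmic density of squares in a set of density $\alpha$ tends to
\[
\min\;\lim_{M\to\infty}\E_{t\leq M}\;\mu\big(A\cap T_1^{-t}A\cap T_2^{-t}A\cap T_1^{-t}T_2^{-t}A\big),
\]
the minimum being over commuting measure-preserving $T_1,T_2$ and sets with $\mu(A)\geq\alpha$.
\end{example}

\noindent The proofs restrict a set to a random arithmetic grid of bounded size, as in the argument of Varnavides \cite{Var}. If the grid has side $M$ and step $\lambda\approx N/M$, it sees only the parameters $t=\lambda n$ with $n\leq M$. These form a vanishing proportion of $[N]$ as $M\to\infty$ \cite{Erdos}. We show that the expected count is nevertheless correct. The reason is that the distribution of $\lambda n$ is close to uniform in the Gowers norms, and a correlation sequence cannot detect the difference.

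Random sampling was used to build correspondence principles that preserve Gowers norms by Tao and Ziegler \cite{TZ} in finite vector spaces, and by Towsner \cite{Tow} in cyclic groups. Random dilation is also the standard source of strongly stationary processes \cite{Fra}, and the use of logarithmic weights to gain dilation invariance is familiar from \cite{Tao}. The new point here is that the sampling error can be made small uniformly over all systems (Proposition \ref{prop:dilation}).

These results do not determine the order of magnitude of the limits as $\alpha\to0$, which is the problem motivating \cite{CSz}. For progressions, it remains between the construction of Rankin \cite{Rankin} and the quasipolynomial bounds of \cite{OAI}. Nor do we settle \cite[Question 2.7]{CSz}, or prove convergence on the groups $\Z_p^d$.

In Section \ref{sec:transf} we derive the results above from two transference theorems, and reduce these to two propositions. The first proposition is proved in Sections \ref{sec:weights} and \ref{sec:dilates}, and the second in Section \ref{sec:density}. Section \ref{sec:counter} shows that logarithmic weights and homogeneity are both needed for the transference to a system.

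\section{Transference results for homogeneous patterns}\label{sec:transf}

\noindent Implied constants may depend on $P$ and on $a_1,\dots,a_d$ throughout. Translating $P$ changes none of the quantities above, so we assume that $0\in P$.

\begin{theorem}[Transference between boxes]\label{thm:boxes}
For every pattern $P$ and $\epsilon>0$ there is $M_0$ with the following property. If $M\geq M_0$ and $N$ is large enough in terms of $P,\epsilon,M$, then there is a random pair $(y,\lambda)\in\Z^d\times\N$ such that, for every $A\subset B_N$, the set $A'=\{m\in\Z^d:y+\lambda\star m\in A\}$ lies in $B_M$ and satisfies
\[
\big|\E\,S_P(A':B_M)-S_P(A:B_N)\big|\leq\epsilon,\qquad \E\,\Big|\frac{|A'|}{M^a}-\frac{|A|}{N^a}\Big|\leq\epsilon.
\]
\end{theorem}

\begin{theorem}[Transference to a system]\label{thm:systems}
Let $\X_n=(X_n,\mu_n,T_n,A_n)$ be systems and let $N_n\to\infty$. Then there is a system $\X$ such that, along a subsequence, $\mu_n(A_n)\to\mu(A)$ and
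\[
\Elog_{t\leq N_n}\,I_{\X_n,P}(t)\to S_P(\X)\quad\text{for every pattern }P.
\]
\end{theorem}

\subsection{Deduction of the main results}\hfill

\begin{proof}[Proof of Theorem \ref{thm:conv}]
Adding one point to a subset of $B_M$ increases $S_P$ by at most $|P|M^{-a}$. Apply Theorem \ref{thm:boxes} to a set $A$ attaining $m_P(\alpha,B_N)$. We can enlarge $A'$ to a set of density at least $\alpha$ by adding, in expectation, at most $\epsilon M^a+1$ points. Hence
\[
m_P(\alpha,B_M)\leq m_P(\alpha,B_N)+\epsilon+|P|(\epsilon+M^{-a}).
\]
Take the lower limit in $N$, then the upper limit in $M$, and let $\epsilon\to0$. This proves convergence.

For colourings, apply Theorem \ref{thm:boxes} to each class of an optimal colouring of $B_N$. The sets $A_1',\dots,A_r'$ are disjoint. By the case $A=B_N$, they miss at most $\epsilon M^a$ points of $B_M$ in expectation. Colour these points arbitrarily and conclude as before.
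\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For the first part, regard $A_n$ as a subset of $\prod_j\Z/N_n^{a_j}\Z$, on which $\Z^d$ acts by translation. This gives a system $\X_n$. For $t\leq N_n$, the only additional copies of $P$ are those that wrap around, so $I_{\X_n,P}(t)=I_{A_n,P}(t)+O(t/N_n)$. Since $\Elog_{t\leq N}\,t/N\to0$, Theorem \ref{thm:systems} gives the claim.

For the second part, let $N'=\lfloor N/\log N\rfloor$ and tile $\Z^d$ by translates of $B_{N'}$. The tiles contained in $B_N$ cover a proportion $1-o(1)$ of it, and their number tends to infinity. For each such tile $Q$ choose $x_Q\in X$ independently with law $\mu$, and put
\[
A_N=\bigcup_Q\{m\in Q:T^mx_Q\in A\},\qquad Z_Q=\Elog_{t\leq N}\frac{|\{x:x+t\star P\subset A_N\cap Q\}|}{|Q|}.
\]
The values $t\leq N/(\log N)^2$ have total logarithmic weight $1-o(1)$. Uniformly for these $t$, the copy $x+t\star P$ lies in a single tile for all but a proportion $o(1)$ of the points $x$. Therefore $S_P^{\log}(A_N:B_N)=\E_QZ_Q+o(1)$, and each $Z_Q$ has mean $\Elog_{t\leq N}I_{\X,P}(t)+o(1)$. By partial summation this mean tends to $S_P(\X)$.

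The $Z_Q$ are independent and lie in $[0,1]$, so $S_P^{\log}(A_N:B_N)\to S_P(\X)$ in probability. In the same way $|A_N|/N^a\to\mu(A)$ in probability. There are countably many patterns, so a diagonal argument gives the required deterministic sets.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
Let $c_N$ be the infimum in the middle of \eqref{eq:main}. The logarithmic averages of a fixed system tend to $S_P(\X)$, so $\limsup c_N\leq c_P(\alpha)$. By Theorem \ref{thm:systems}, every limit point of $(c_N)$ equals $S_P(\X)$ for some system with $\mu(A)\geq\alpha$. Hence $c_N\to c_P(\alpha)$, and the infimum is attained.

The first part of Theorem \ref{thm:main} gives $\liminf m_P^{\log}(\alpha,B_N)\geq c_P(\alpha)$. The second part gives the matching upper bound, after we add $o(N^a)$ points to reach density $\alpha$.
\end{proof}

\subsection{A reduction of Theorems \ref{thm:boxes} and \ref{thm:systems}}\hfill

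\noindent Call a positive integer \emph{$w$-rough} if it has no prime factor at most $w$. From now on $\eta$ is the reciprocal of an integer greater than $2$, and
\[
\Lambda(L)=\Lambda_{\eta,w}(L)=\{\lambda\in\N:\ L<\lambda\leq(1+\eta)L,\ \lambda\text{ is $w$-rough}\}.
\]
The central estimate is the following. Its threshold for $M$ depends neither on the system nor on $w$.

\begin{proposition}\label{prop:dilation}
For every $P$ and $\eta$ there is $C$ with the following property. If $M,w\geq C$ are integers and $L$ is large enough in terms of $P,\eta,M,w$, then every system $\X$ satisfies
\[
\E_{n\leq M}\,\E_{\lambda\in\Lambda(L)}\,I_{\X,P}(\lambda n)=\E_{t\leq ML}\,I_{\X,P}(t)+O(\eta).
\]
\end{proposition}

\noindent Given $M$ and $N$, let $L=N/M$. We define the \emph{random grid} by choosing $\lambda$ uniformly from $\Lambda(L)$, and then $y$ uniformly from $B_\lambda$. Since $\lambda M>N$, the set $A'$ in Theorem \ref{thm:boxes} is then contained in $B_M$.

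\begin{proposition}\label{prop:density}
Let $w>2/\eta$. If $M$ is large enough in terms of $\eta,w$, and $N$ is large enough in terms of $\eta,w,M$, then for every $A\subset B_N$ the random grid satisfies
\[
\E\,\big(|A'|/M^a-|A|/N^a\big)^2=O(\eta^{1/2}).
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:boxes}]
For fixed $\lambda$, each point of $\Z^d$ is uniquely of the form $y+\lambda\star m$ with $y\in B_\lambda$. Since $\lambda\star(n\star v)=(\lambda n)\star v$, we obtain
\begin{equation}\label{eq:firstmoment}
\E_{y\in B_\lambda}\,I_{A',P}(n)=(L/\lambda)^a\,I_{A,P}(\lambda n)=I_{A,P}(\lambda n)+O(\eta).
\end{equation}
Let $K=1+2\max_{v\in P}\|v\|_\infty$, and regard $A$ as a subset of $\prod_j\Z/(KN)^{a_j}\Z$. For $t\leq2N$ no copy in $A$ wraps around, so the resulting system satisfies $I_{A,P}(t)=K^aI_{\X,P}(t)$ in that range.

Fix $w>\max(C,2/\eta)$. By \eqref{eq:firstmoment} and Proposition \ref{prop:dilation}, we have $\E\,S_P(A':B_M)=S_P(A:B_N)+O(\eta)$ when $M$, and then $N$, is large. Together with Proposition \ref{prop:density}, this proves the theorem once $\eta$ is small in terms of $\epsilon$.
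\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:systems}]
Pass to a subsequence along which $\mu_n(A_n)\to\alpha$ and $\Elog_{t\leq N_n}I_{\X_n,P}(t)\to\ell_P$ for every $P$. Let $X=\{0,1\}^{\Z^d}$, let $T$ be the shift, and let $A$ be the set of points whose coordinate at the origin is $1$. For a shift-invariant probability measure $\rho$, write $I_{\rho,P}$ for the correlation sequence of $(X,\rho,T,A)$.

Choose a $w$-rough $\lambda\leq N_n$ with probability proportional to $1/\lambda$, and independently choose $x\in X_n$ with law $\mu_n$. Let $\rho_{n,w}$ be the law of $\big(1_{A_n}(T_n^{\lambda\star m}x)\big)_{m\in\Z^d}$. This measure is shift-invariant, and
\[
\rho_{n,w}(A)=\mu_n(A_n),\qquad I_{\rho_{n,w},P}(k)=\E_\lambda\,I_{\X_n,P}(\lambda k)\quad(k\in\N).
\]
After passing to a further subsequence, $\rho_{n,w}$ converges weakly to some $\rho_w$ for each $w$. Let $\mu$ be a weak limit point of $\rho_w$ as $w\to\infty$, and let $\X=(X,\mu,T,A)$. Then $\mu(A)=\alpha$.

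Fix $P,\eta$ and $M,w\geq C$, and write $N=N_n$. Choose $L$ at random with $\log L$ uniform on $[0,\log N]$, and ignore the event, of probability $o(1)$, that $L$ is too small for Proposition \ref{prop:dilation}. Let $\kappa$ be the density of the $w$-rough integers, so that $|\Lambda(L)|\sim\kappa\eta L$. A uniform element of $\Lambda(L)$ equals a given large $w$-rough $\lambda\leq N$ with probability asymptotic to
\[
\frac1{\log N}\int_{\lambda/(1+\eta)}^{\lambda}\frac{\ud L}{\kappa\eta L^2}=\frac1{\kappa\lambda\log N}.
\]
Its law is therefore within $o(1)$, in total variation, of the law used to define $\rho_{n,w}$. Similarly, a uniform integer in $[1,ML]$ equals a given large $t\leq N$ with probability asymptotic to $(1/t-1/(MN))/\log N$. Its law is within $o(1)$ of the logarithmic distribution on $[N]$.

Averaging Proposition \ref{prop:dilation} over $L$ and letting $n\to\infty$, we conclude that
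\[
\E_{k\leq M}\,I_{\rho_w,P}(k)=\ell_P+O(\eta).
\]
The left side involves only finitely many cylinder sets. We may thus let $w\to\infty$ with $M$ fixed, and the same estimate holds for $\mu$. It holds for every $M\geq C(P,\eta)$, and $\eta$ is arbitrary, so $S_P(\X)=\ell_P$.
\end{proof}

\section{Uniformity of divisor weights and sieve weights}\label{sec:weights}

\noindent This section shows that two periodic weights are close to $1$ in the norm $U^s$, whose definition is recalled in Appendix \ref{app}. The computations are linear forms estimates in the style of \cite{GTprimes}; for the divisor function itself, see \cite{Mat}.

Fix $s\geq2$ and an integer $z\geq2$, and let $W=\prod_{p\leq z}p$. For $\omega\in\{0,1\}^s$ write $t_\omega=t+\omega\cdot h$, where $(t,h)$ is uniform in $(\Z/Q\Z)^{1+s}$ and $Q$ is a common period of the functions involved. Any two of the variables $t_\omega$ are independent and uniform. For a real periodic $\nu$ we have
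\begin{equation}\label{eq:expand}
\|\nu-1\|_{U^s}^{2^s}=\sum_{\Omega\subset\{0,1\}^s}(-1)^{|\Omega|}\;\E_{t,h}\prod_{\omega\in\Omega}\nu(t_\omega).
\end{equation}
If every average on the right is $1+O_s(1/z)$, then the left side is $O_s(1/z)$.

\begin{lemma}\label{lem:sieve}
For $w\geq z$, let $\nu(t)=\prod_{z<p\leq w}(1-1/p)^{-1}1_{p\nmid t}$. Then $\|\nu-1\|_{U^s}^{2^s}=O_s(1/z)$, uniformly in $w$.
\end{lemma}

\begin{proof}
By pairwise independence and inclusion--exclusion, a prime $p$ divides none of the $t_\omega$, $\omega\in\Omega$, with probability $1-|\Omega|/p+O_s(p^{-2})$. By the Chinese remainder theorem, each average in \eqref{eq:expand} is $\prod_{z<p\leq w}(1+O_s(p^{-2}))=1+O_s(1/z)$.
\end{proof}

\begin{lemma}\label{lem:divisor}
Fix $b$ coprime to $W$ and $0<\beta_1<\beta_2$. Let
\[
E_M=\{r\in\N:\ r\equiv b\bmod W,\ \beta_1M<r\leq\beta_2M\},\qquad \nu_M(t)=\E_{r\in E_M}\,r1_{r\mid t}.
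\]
Then $\limsup_{M\to\infty}\|\nu_M-1\|_{U^s}^{2^s}=O_s(1/z)$, with an implied constant depending only on $s$.
\end{lemma}

\begin{proof}
Fix $\Omega$. The corresponding average in \eqref{eq:expand} is the mean, over $\mathbf r\in E_M^\Omega$, of
\[
D(\mathbf r)=\Big(\prod_{\omega\in\Omega}r_\omega\Big)\,\mathbb P\big(r_\omega\mid t_\omega\text{ for all }\omega\in\Omega\big).
\]
Each condition $r_\omega\mid t_\omega$ defines a subgroup of index $r_\omega$. The index of an intersection is at most the product of the indices, so $D(\mathbf r)\geq1$. Equality holds if $|\Omega|\leq2$, so suppose that $|\Omega|\geq3$.

The quantity $D(\mathbf r)$ is a product of factors indexed by primes. Let $e_1\geq e_2\geq\cdots$ be the exponents of $p$ in the numbers $r_\omega$. Keeping only the two strongest conditions bounds the probability at $p$ by $p^{-e_1-e_2}$. So the factor at $p$ is at most $p^{e_3+e_4+\cdots}$. With $V_{p,j}=\{\omega:p^j\mid r_\omega\}$, we have
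\[
e_3+e_4+\cdots=\sum_{j\geq1}\max(|V_{p,j}|-2,0).
\]
For each $V\subset\Omega$ with $|V|\geq3$, let $q_V$ be the product of $p$ over all pairs $(p,j)$ with $V_{p,j}=V$. Then $q_V$ is $z$-rough, the number $Q_\omega=\prod_{V\ni\omega}q_V$ divides $r_\omega$, and $D(\mathbf r)\leq\prod_Vq_V^{|V|-2}$. Summing over all tuples $(q_V)$ of $z$-rough numbers, and using the independence of the $r_\omega$, we get
\begin{equation}\label{eq:majorant}
\E_{\mathbf r}\,D(\mathbf r)\leq\sum_{(q_V)}\ \prod_Vq_V^{|V|-2}\ \prod_{\omega\in\Omega}\mathbb P_{r\in E_M}(Q_\omega\mid r).
\end{equation}

For each fixed $z$-rough $q$, the probability that $q\mid r$ tends to $1/q$ as $M\to\infty$. For all large $M$ it is also at most $\beta_2M/(q|E_M|)\leq K/q$, where $K$ does not depend on $M$ or $q$. Since $\prod_\omega Q_\omega=\prod_Vq_V^{|V|}$, the summand in \eqref{eq:majorant} is dominated by $K^{|\Omega|}\prod_Vq_V^{-2}$. Dominated convergence gives
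\[
\limsup_{M\to\infty}\E_{\mathbf r}\,D(\mathbf r)\leq\prod_V\ \sum_{q\ z\text{-rough}}q^{-2}\leq(1+1/z)^{2^{|\Omega|}}=1+O_s(1/z).
\]
The lemma now follows from \eqref{eq:expand}.
\end{proof}

\section{Averages of correlation sequences along random dilates}\label{sec:dilates}

\noindent We now prove Proposition \ref{prop:dilation}. Small primes and the size of $n$ are handled directly, by a version of the $W$-trick of \cite{GTprimes}. The two lemmas above handle the large primes.

\begin{proof}[Proof of Proposition \ref{prop:dilation}]
Write $I=I_{\X,P}$ and $N=ML$. Let $s$ be given by Lemma \ref{lem:anti}. Choose $z=z(P,\eta)$ so large that the norms in Lemmas \ref{lem:sieve} and \ref{lem:divisor} are at most $\eta$, in the latter case for all large $M$. We shall take $C\geq z$. Below, $o(1)$ refers to $L\to\infty$ with $\eta,M,w$ fixed, and is uniform over systems.

We use Lemma \ref{lem:anti} in the following form. Let $\nu$ be a fixed periodic function with $\|\nu-1\|_{U^s}\leq\eta$. Let $R\subset\N$ be a progression whose length tends to infinity and whose difference is coprime to the period of $\nu$. Then, for every $k\in\N$,
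\begin{equation}\label{eq:remove}
\E_{t\in R}\,\nu(t)I(kt)=\E_{t\in R}\,I(kt)+O(\eta)+o(1).
\end{equation}
Indeed, parametrizing $R$ turns $\nu-1$ into one of finitely many periodic functions, all of which have the same $U^s$ norm.

\medskip
\noindent\emph{Step 1: removing the primes between $z$ and $w$.} For $c$ coprime to $W$, let $\Lambda_c$ be the set of $\lambda\equiv c\bmod W$ in $(L,(1+\eta)L]$. Let $\nu$ be the weight in Lemma \ref{lem:sieve}. On $\bigcup_c\Lambda_c$ it is a constant multiple of the indicator of $\Lambda(L)$, and its mean on each $\Lambda_c$ is $1+o(1)$. So \eqref{eq:remove} gives, for each $n\leq M$,
\[
\E_{\lambda\in\Lambda(L)}\,I(\lambda n)=\E_c\,\E_{\lambda\in\Lambda_c}\,I(\lambda n)+O(\eta)+o(1).
\]
It therefore suffices to prove the proposition with a single $\Lambda_c$ in place of $\Lambda(L)$. The parameter $w$ plays no further role.

\medskip
\noindent\emph{Step 2: partitioning $[M]$.} For $g\in\N$ with all prime factors at most $z$, and $b\in(\Z/W\Z)^\times$, let
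\[
\Gamma_{g,b}=\{gr:\ r\in\N,\ r\equiv b\bmod W\}.
\]
These progressions partition $\N$. Their densities $1/(gW)$ sum to $1$, because $\sum_g1/g=\prod_{p\leq z}(1-1/p)^{-1}$. Choose $g_0$ so that those with $g\leq g_0$ have total density at least $1-\eta$. Partition $(\eta M,M]$ into the intervals
\[
J_u=(uM,(u+\eta^3)M],\qquad u\in\eta^3\Z\cap[\eta,1).
\]
The number of cells $J_u\cap\Gamma_{g,b}$ with $g\leq g_0$ is bounded in terms of $P$ and $\eta$.

\medskip
\noindent\emph{Step 3: averaging over one cell.} Fix such a cell, and let $R=\Gamma_{g,bc}\cap(uN,(1+\eta)uN]$. If $n=gr$ lies in the cell, then $r$ is coprime to $gW$, and so
\[
\{\lambda n:\lambda\in\Lambda_c\}=\{t\in\Gamma_{g,bc}:\ nL<t\leq(1+\eta)nL,\ r\mid t\}.
\]
The endpoints of this interval are within $2\eta^3N$ of $uN$ and $(1+\eta)uN$, and its length is at least $\eta^2N$. Hence
\[
\E_{\lambda\in\Lambda_c}\,I(\lambda n)=\E_{t\in R}\,r1_{r\mid t}\,I(t)+O(\eta)+o(1).
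\]
Averaging over $n$ in the cell replaces $r1_{r\mid t}$ by the weight $\nu_M$ of Lemma \ref{lem:divisor}, with $\beta_1=u/g$ and $\beta_2=(u+\eta^3)/g$. This weight has a period coprime to $gW$. If $C$ is large enough, then $\|\nu_M-1\|_{U^s}\leq\eta$ for every cell and every $M\geq C$. By \eqref{eq:remove},
\begin{equation}\label{eq:cell}
\E_{n\in J_u\cap\Gamma_{g,b}}\,\E_{\lambda\in\Lambda_c}\,I(\lambda n)=\E_{t\in R}\,I(t)+O(\eta)+o(1).
\end{equation}

\medskip
\noindent\emph{Step 4: summing over the cells.} Multiply \eqref{eq:cell} by $1/(gW)$ and sum over $b$ and $g\leq g_0$. For $C$ large, the proportion of $J_u$ lying in $\Gamma_{g,b}$ is $(1+O(\eta))/(gW)$. Also $b\mapsto bc$ permutes the reduced residues. We obtain
\[
\E_{n\in J_u}\,\E_{\lambda\in\Lambda_c}\,I(\lambda n)=H(u)+O(\eta)+o(1),\qquad H(u)=\frac1\eta\int_1^{1+\eta}I(\lceil\theta uN\rceil)\ud\theta.
\]
By the comparison of intervals made in Step 3, the function $H$ varies by $O(\eta)$ on $[u,u+\eta^3]$. Averaging over $u$ therefore gives
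\[
\E_{n\leq M}\,\E_{\lambda\in\Lambda_c}\,I(\lambda n)=\frac1\eta\int_1^{1+\eta}\!\!\int_0^1I(\lceil\theta uN\rceil)\ud u\ud\theta+O(\eta)+o(1).
\]
For each $\theta$, the inner integral is the mean of $I(\lceil\cdot\rceil)$ on $(0,\theta N]$. This equals $\E_{t\leq N}I(t)+O(\eta)+o(1)$, as required.
\end{proof}

\section{The density of a set on a random grid}\label{sec:density}

\noindent We do not know that $m_P(\alpha,B_N)$ is asymptotically convex in $\alpha$. For this reason the density of $A'$ has to be concentrated, and not merely correct on average. The variance is controlled by ordinary Fourier analysis.

Write $e(\xi)=\exp(2\pi i\xi)$, and let $\|\xi\|$ be the distance from $\xi$ to $\Z$. For $Y\in\N$ put
\[
D_Y(\xi)=\frac1Y\sum_{|h|<Y}e(h\xi),\qquad\text{so that}\qquad|D_Y(\xi)|\leq\min\Big(2,\frac1{2Y\|\xi\|}\Big).
\]

\begin{lemma}\label{lem:kernel}
Let $k\in\{a_1,\dots,a_d\}$. Under the hypotheses of Proposition \ref{prop:density}, uniformly in $\xi\in\T$,
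\[
\E_{\lambda\in\Lambda(L)}\,\big|D_{M^k}(\lambda^k\xi)-D_{N^k}(\xi)\big|=O(\eta^{1/2}).
\]
\end{lemma}

\begin{proof}
Let $K=\eta^{-1/2}$. Suppose first that $\xi=\beta/N^k$ with $|\beta|\leq K$. By comparison with a Riemann sum, $D_Y(x/Y)=F(x)+O((1+|x|)/Y)$, where $F(x)=\int_{-1}^1e(xu)\ud u$ is Lipschitz. We also have $M^k\lambda^k\xi=(\lambda/L)^k\beta=\beta+O(\eta K)$. The estimate follows for large $M$ and $N$.

Now suppose that $\|\xi\|>K/N^k$, so that $|D_{N^k}(\xi)|\leq1/K$. Call $\lambda$ \emph{bad} if $\|\lambda^k\xi\|\leq K/M^k$. For all other $\lambda$ we have $|D_{M^k}(\lambda^k\xi)|\leq1/K$. So it is enough to show that at most a proportion $\eta$ of $\Lambda(L)$ is bad.

Assume otherwise. The bad integers then have density in $[1,2L]$ bounded below in terms of $\eta$ and $w$. By Lemma \ref{lem:recurrent}, we can write $\xi=b/q+\beta$ with $b$ coprime to $q$, where $q\leq C'$ and $|\beta|\leq C'/N^k$. Here $C'$ does not depend on $M$ or $N$. In particular $|\lambda^k\beta|\leq2^kC'/M^k$ for all $\lambda\in\Lambda(L)$.

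If $q=1$, then for large $M$ we have $\|\lambda^k\xi\|=\lambda^k|\beta|>K/M^k$, so no $\lambda$ is bad. If $q>1$, then for large $M$ every bad $\lambda$ satisfies $q\mid\lambda^k$. It is therefore divisible by a fixed prime $p\leq C'$ dividing $q$. The proportion of such elements of $\Lambda(L)$ is $0$ if $p\leq w$, and is $1/p+o(1)<2/w<\eta$ otherwise. Both cases contradict the assumption.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:density}]
Put $\alpha=|A|/N^a$ and $\Phi=|A'|/M^a$. As in \eqref{eq:firstmoment}, we have $\E\,\Phi=\alpha+O(\eta)$. Let
\[
G(h)=N^{-a}|A\cap(A-h)|=\int_{\T^d}e(h\cdot\xi)\ud\sigma(\xi),
\]
where $\ud\sigma=N^{-a}|\widehat{1_A}(\xi)|^2\ud\xi$ is a positive measure of mass $\alpha$. The function $G$ vanishes unless $|h_j|<N^{a_j}$ for all $j$. Hence
\[
\alpha^2=N^{-a}\sum_hG(h)=\int\prod_jD_{N^{a_j}}(\xi_j)\ud\sigma(\xi).
\]
For fixed $\lambda$, the sum $\sum_{y\in B_\lambda}|A'|^2$ counts the pairs in $A$ whose difference lies in $\lambda\star\Z^d$. Moreover $G(\lambda\star h)$ vanishes unless $|h_j|<M^{a_j}$ for all $j$. Therefore
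\[
\E_y\,\Phi^2=(L/\lambda)^aM^{-a}\sum_hG(\lambda\star h)=(L/\lambda)^a\int\prod_jD_{M^{a_j}}(\lambda^{a_j}\xi_j)\ud\sigma(\xi).
\]
Average over $\lambda$, and compare the two products one factor at a time using Lemma \ref{lem:kernel}. This gives $\E\,\Phi^2=\alpha^2+O(\eta^{1/2})$, and so $\E(\Phi-\alpha)^2=O(\eta^{1/2})$.
\end{proof}

\noindent This completes the proofs of Theorems \ref{thm:boxes} and \ref{thm:systems}, and with them the proofs of Theorems \ref{thm:conv} and \ref{thm:main} and Corollary \ref{cor:main}.

\section{On extending the exact model -- two counterexamples}\label{sec:counter}

\noindent One might hope that Theorem \ref{thm:systems} holds with unweighted averages, or that one system can serve for polynomials of different degrees in the same transformation. Both statements already fail for two-point patterns. For a $\Z$-system, write $I_\X(t)=\mu(A\cap T^{-t}A)=\int_\T e(t\xi)\ud\sigma(\xi)$, where $\sigma$ is the spectral measure of $1_A$. Our examples are rotations of $\T$ by $\theta$, with $A=[0,1/2)$. For these, $I_\X(t)=1/2-\|t\theta\|$.

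\begin{proposition}
Theorem \ref{thm:systems} is false with $\E_{t\leq N_n}$ in place of $\Elog_{t\leq N_n}$.
\end{proposition}

\begin{proof}
For $\theta=3/(4N)$, the average $\E_{t\leq N}(1/2-\|t\theta\|)$ tends to $5/24$. By the mean ergodic theorem, every system with $\mu(A)=1/2$ has $\lim_M\E_{t\leq M}I_\X(t)\geq1/4$.
\end{proof}

\begin{proposition}
There are $\Z$-systems $\X_N$ such that
\[
\Elog_{t\leq N}\,I_{\X_N}(t)\to\tfrac12,\qquad\Elog_{t\leq N}\,I_{\X_N}(qt^2)\to\tfrac38\quad\text{for every }q\in\N,
\]
while no single system has these limiting averages.
\end{proposition}

\begin{proof}
Take $\theta=1/N$. The first limit is immediate. For $t\leq N^{1/2-\epsilon}$ we have $I_{\X_N}(qt^2)=1/2-o(1)$. On intervals $(Y,(1+\epsilon)Y]$ with $N^{1/2+\epsilon}\leq Y\leq N$, the sequence $qt^2/N$ is asymptotically equidistributed, by van der Corput's second derivative test. There the mean of $I_{\X_N}(qt^2)$ is $1/4+o(1)$. Each of the two ranges has logarithmic weight $1/2-\epsilon+o(1)$. Letting $\epsilon\to0$ gives the limit $3/8$.

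For a single system, Weyl's theorem and dominated convergence give
\[
\lim_{j\to\infty}\lim_{M\to\infty}\E_{t\leq M}\,I_\X(j!\,t^2)=\sigma(\mathbb Q/\Z)\geq\sigma(\{0\})=\lim_{M\to\infty}\E_{t\leq M}\,I_\X(t).
\]
This is incompatible with the values $3/8$ and $1/2$.
\end{proof}

\section{Final remarks}

\noindent Tur\'an densities of hypergraphs exist because of an averaging argument over small subsets \cite{KNS}. Theorem \ref{thm:boxes} is the corresponding argument for arithmetic patterns. It transfers a set from a large box to a smaller one, and this direction alone suffices for convergence. It controls only the expectation of the count, however, which suggests the following question.

\begin{question}
Is $S_P(A':B_M)$ concentrated around $S_P(A:B_N)$ for every pattern $P$?
\end{question}

\noindent The models of \cite{CSz} are explicit and approximate, whereas those of Theorem \ref{thm:main} are exact but abstract. Once the limit is a system, ergodic structure theory applies to it with no loss. For example, on each ergodic component the average over $k$-term progressions can be computed on an inverse limit of $(k-2)$-step nilsystems \cite{HK,Zie}. We do not have a comparable description in higher dimensions.

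\begin{problem}
For $d\geq2$, find an explicit family of systems over which the infimum of $S_P$ equals $c_P(\alpha)$ for every $P$ and $\alpha$.
\end{problem}

\appendix
\section{Background on uniformity norms and polynomial recurrence}\label{app}

\noindent For $u:\Z\to\R$ with period $Q$, the Gowers norm is defined by
\[
\|u\|_{U^s}^{2^s}=\E_{t\in\Z/Q\Z,\ h\in(\Z/Q\Z)^s}\prod_{\omega\in\{0,1\}^s}u(t+\omega\cdot h).
\]
It does not depend on the choice of period, and it is invariant under $t\mapsto b+qt$ when $q$ is coprime to $Q$. We use the following consequence of van der Corput's inequality, due to Frantzikinakis, Host and Kra.

\begin{theorem}[{\cite[Lemma 3.5]{FHK}}]\label{thm:FHK}
Given $d,k,D$, there are $s\geq2$ and $C$ with the following property. Let $T$ be a measure-preserving $\Z^d$-action on a probability space, let $f_1,\dots,f_k$ be measurable functions bounded by $1$, let $p_1,\dots,p_k:\Z\to\Z^d$ be polynomials of degree at most $D$, and let $u:\N\to\R$ be bounded. Then
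\[
\Big\|\E_{n\leq R}\,u(n)\prod_{i=1}^kf_i\circ T^{p_i(n)}\Big\|_{L^2}\leq C\,\|u1_{[R]}\|_{U^s(\Z/sR\Z)}+o(1)
\]
as $R\to\infty$, where the term $o(1)$ depends only on $d,k,D$ and $u$.
\end{theorem}

\begin{lemma}\label{lem:anti}
For every pattern $P$ there is $s\geq2$ such that, for every periodic $u:\Z\to\R$,
\[
\big|\E_{n\leq R}\,u(n)\,I_{\X,P}(b+qn)\big|\leq O(\|u\|_{U^s})+o(1)
\]
as $R\to\infty$. The estimate is uniform over systems $\X$ and over progressions $b+q[R]\subset\N$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{thm:FHK} with all $f_i$ equal to $1_A$ and with the polynomials $n\mapsto(b+qn)\star v$, $v\in P$. Since $s\geq2$, a cube in $\Z/sR\Z$ with all vertices in $[R]$ is a cube in $\Z$. These cubes are parametrized by the lattice points in the dilate by $R$ of a fixed polytope of volume at most $1$. Those points equidistribute modulo the period of $u$. Hence $\limsup_R\|u1_{[R]}\|_{U^s(\Z/sR\Z)}\leq\|u\|_{U^s}$.
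\end{proof}

\noindent Finally, we use the case of a monomial in a lemma of Green and Tao.

\begin{lemma}[{\cite[Lemma 4.5]{GTorb}}]\label{lem:recurrent}
For $k\geq1$ and $0<\delta<1/2$ there is $C$ with the following property. Let $R\geq C$ and $0<\epsilon\leq\delta/4$, and suppose that $\|n^k\xi\|\leq\epsilon$ for at least $\delta R$ integers $n\in[R]$. Then $\|q\xi\|\leq C\epsilon R^{-k}$ for some integer $1\leq q\leq C$.
\end{lemma}

\end{document}
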